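\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\mic}{\operatorname{mic}}
\newcommand{\hot}{\mathbin{\hat\otimes}}

\title{Tate classes in Kummer towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a map from a smooth projective variety of characteristic $0$ to the projective line. We show that, from some level on, the covers obtained by extracting $p^n$-th roots of $f$ acquire no new $p$-adic Tate classes, in any codimension, other than classes supported on fibres. If $f$ is smooth over $0$ and $\infty$, this reduces the Tate conjecture for the whole tower to finitely many varieties. We also prove an irreducibility theorem for the Galois representations that occur in such towers. The proofs use Sen theory over the open disc of characters, and involve only a decomposition group at $p$.
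\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Kummer towers}
Fix a prime $p$ and a field $k$ finitely generated over $\mathbf Q$. Let $X$ be a smooth projective variety over $k$, let $f:X\to\PP$ be nonconstant, and let $U$ be the largest open subset of $\Gm=\operatorname{Spec}k[t^{\pm1}]$ over which $f$ is smooth. Adjoining $t^{1/p^n}$ gives a cover $U_n\to U$. Put $X_n^\circ=X\times_{\PP}U_n$, and choose smooth projective compactifications $X_n$ of the $X_n^\circ$ that form a tower over $X$.

A \emph{Tate class} on $X_n$ is an element of $H^{2j}(X_{n,\bar k},\Qp(j))$ fixed by an open subgroup of $\operatorname{Gal}(\bar k/k)$. The Tate conjecture predicts that these are the linear combinations of classes of algebraic cycles. Call a class \emph{vertical} if it vanishes on $X_n^\circ$. Each singular fibre of $f$ over $\Gm$ is repeated $p^n$ times in $X_n$, so vertical classes may well multiply along the tower. The problem is whether other Tate classes keep appearing. It has been studied in the following cases.

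\quad $\bullet$ For Fermat varieties the cohomology is described by Jacobi sums, and the problem is combinatorial (Shioda \cite{Sh}).

\quad $\bullet$ For divisors on an elliptic surface, one is asking whether the Mordell--Weil rank is bounded in the tower. Stiller \cite{St} and Fastenberg \cite{Fas} bound it under restrictions on the singular fibres. Silverman \cite{Si} gives a conditional bound which grows with the degree.

\quad $\bullet$ Ellenberg \cite{El} treats the same question through the Galois action on the Iwasawa module of the tower. He obtains boundedness under a hypothesis of large Galois image.

Over finite fields the answer is different, since ranks can be unbounded in Kummer covers \cite{Ul}. In codimension $\geq2$ we know of no earlier result for an arbitrary $f$.

\subsection{Tate classes}
Our first result settles the problem for every $X$, $f$ and $p$.

\begin{theo}\label{A}
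There is an integer $n_0$ such that, for all $n\geq n_0$ and in every codimension, each Tate class on $X_n$ is the sum of a vertical Tate class and of the pullback of a Tate class on $X_{n_0}$.
\end{theo}

\begin{coro}\label{Acor}
{\rm (i)} Suppose that $f$ is smooth over $0$ and $\infty$, and take for $X_n$ the base change of $X$ by $t\mapsto t^{p^n}$. Suppose that the Tate conjecture holds in codimension $j$ for $X_{n_0}$, and in codimension $j-1$ for resolutions of the components of the singular fibres of $f$. Then it holds in codimension $j$ for all the $X_n$.

{\rm (ii)} For any $f$ and $n\geq n_0$, an absolute Hodge class of degree $4$ on $X_{n,\bar k}$ is the sum of an algebraic class and of a class coming from $X_{n_0}$.
\end{coro}

\begin{rema}
(i) We prove nothing about the Tate conjecture for $X_{n_0}$ itself, and we give no bound for $n_0$.

(ii) The method requires the prime of the coefficients to be the prime of the tower.
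\end{rema}

\subsection{De Rham local systems}
Theorem~\ref{A} comes from a statement over a $p$-adic field. Let $K/\Qp$ be finite, let $G_K=\operatorname{Gal}(\Kb/K)$, and let $H_K$ be the kernel of the cyclotomic character $\cyc$. Say that a vector is \emph{$H$-finite} if an open subgroup of $H_K$ fixes it. This notion is insensitive to Tate twists.

Let $\LL$ be a $\overline{\mathbf Q}_p$-local system on a dense open subset $U$ of $\mathbf G_{m,K}$. We say that $\LL$ has \emph{no Kummer part} if $H^0(U_{\Kb}[t^{1/m}],\LL)=0$ for all $m\geq1$. The letter $\chi$ denotes a character of the geometric Galois group of one of the covers $U_n\to U$, and \emph{almost all} means all but finitely many.

\begin{theo}\label{B}
If $\LL$ is de Rham and has no Kummer part, then for almost all $\chi$ the space $H^1(U_{\Kb},\LL\otimes\chi)$ has no nonzero $H$-finite vector.
\end{theo}

Let $j:U\to\PP$ be the inclusion, and let $V(\LL,\chi)=H^1(\PP_{\Kb},j_*(\LL\otimes\chi))$ be the parabolic cohomology. We call $\LL$ \emph{geometric} if it is a subquotient of a Tate twist of $R^ig_*\overline{\mathbf Q}_p$, with $g$ smooth and projective over $U$.

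\begin{theo}\label{C}
Let $\LL$ be geometric. Suppose that $\LL_{\Kb}$ is irreducible, and is not generically isomorphic to its translate by any $\lambda\neq1$ in $\Kb^\times$. Then for almost all $\chi$, every open subgroup of $H_K$ acts irreducibly on $V(\LL,\chi)$.
\end{theo}

\begin{rema}
Lawrence and Sawin \cite{LS} prove that the cohomology of a hypersurface in an abelian variety, twisted by a general character, has large monodromy when the hypersurface moves in a family. In Theorem~\ref{C} the local system does not move, and the group is a local Galois group.
\end{rema}

\subsection{The disc of characters}
The spaces $H^1(U_{\Kb},\LL\otimes\chi)$ are the fibres, at the roots of unity, of a $G_K$-equivariant vector bundle $M$ on the open unit disc. This is the Mellin transform of Gabber and Loeser \cite{GL}; its Galois action was studied for the Fermat tower by Ihara \cite{Ih}.

We examine a $G_K$-stable subbundle $N$ of $M$ in two ways. Near the trivial character, the de Rham comparison theorem attaches to $N$ an algebraic section $v$ of the connection associated with $\LL$. On the whole disc, Sen theory attaches to each singular point $b\in\Gm$ a map from $M$ to a module that remembers the Kummer class of $b$. Near the trivial character, this map is the microlocalization of $v$ at $b$. A nonzero section of a connection cannot avoid its singularities, and this forces $N$ to be large.

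The local maps are $p$-adic analogues of stationary phase \cite{La,Ma}. They are computed by the method of Tate and Sen \cite{Ta,Se}, in the geometric form used by Faltings \cite{Fal} and Pan \cite{Pa}. Two devices are taken from Berger and Colmez \cite[\S\S3.2, 4.5 and 6]{BC}: applying this method to Banach spaces of analytic functions, and removing a cocycle by the exponential of a period. The interpolation in \S\ref{interp} is of the kind used by Hida \cite{Hi}.

\section{Reminders and complements}

From now on $K$ is both the base field and the field of coefficients, and unlabelled tensor products are over $K$. To \emph{enlarge $K$} is to replace it by a finite extension in both roles. Let $C$ be the completion of $\Kb$. Fix a generator $\varepsilon=(\varepsilon_n)$ of $\Zp(1)$, and let $\tau=\log[\varepsilon]\in\bdr^+$.

\subsection{Functions on the disc}\label{disc}
Let $\Lambda=\OO_K[\![x-1]\!]$, with $g(x)=x^{\cyc(g)}$ for $g\in G_K$, and let $\sigma=\log x$. The letter $A$ denotes the $K$-affinoid algebra of a disc $|x-1|\leq\rho<1$, and $A_C=A\hot C$. The fields of meromorphic functions on the open disc are
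\[ \KK=\bigcap_A\operatorname{Frac}A\subset K(\!(\sigma)\!),\qquad \KK_C=\bigcap_A\operatorname{Frac}A_C\subset C(\!(\sigma)\!). \]
The group $G_K$ acts both on $x$ and on $C$. For $\alpha\in C$, put $x^\alpha=\exp(\alpha\sigma)\in C[\![\sigma]\!]$.

A \emph{cocycle} is a continuous $1$-cocycle $a:G_K\to\Zp(1)=\Zp\varepsilon$. The Kummer cocycle $\kappa_b$ of $b\in K^\times$ is a coboundary if and only if $b$ is a root of unity of order prime to $p$. By Tate's theorem \cite{Ta}, $H^0$ and $H^1$ of $G_K$ in $C(i)$ vanish for $i\neq0$. Hence $C(\!(\sigma)\!)^{G_K}=K$, and each cocycle can be written $a(g)=\cyc(g)g(\alpha)-\alpha$ for a unique $\alpha\in C$.

\begin{lemm}\label{rk1}
Let $a$ and $\alpha$ be as above.

{\rm (i)} The solutions in $C(\!(\sigma)\!)$ of $g(F)=x^{a(g)}F$, for $g\in G_K$, form the line $Kx^\alpha$.

{\rm (ii)} If $x^\alpha\in\KK_C$, then $a$ is a coboundary.

{\rm (iii)} We have $\KK_C\cap x^\alpha K(\!(\sigma)\!)\subset\KK$.
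\end{lemm}

\begin{proof}
The series $x^\alpha$ is a solution, which gives (i).

Suppose that $\beta\in C$ and $x^\beta\in\KK_C$. The logarithmic derivative of $x^\beta$ is $\beta/x$, so this function has neither zeros nor poles. It therefore lies in $\OO_C[\![x-1]\!]$, and defines an endomorphism of the formal multiplicative group over $\OO_C$. Hence $\beta\in\Zp$. This gives (ii).

Let $F\neq0$ be in the intersection of (iii). Write $F^g$ for the result of applying $g$ to the coefficients only. Then $F^g/F=x^{g(\alpha)-\alpha}$ is in $\KK_C$, so $g(\alpha)-\alpha\in\Zp$. Since $a(g)\in\Zp$, we get $\alpha\in\Qp$, and so $F^g=F$ for all $g$. On each closed disc, the polar divisor of $F$ is then defined by a polynomial over $K$. Thus $F\in\KK$.
\end{proof}

For $l\geq1$, let $\BB_l(A)$ be the localization of $A\hot\bdr^+/\tau^l$ at the prime ideal $(\tau)$. It is an Artinian local ring with residue field $\operatorname{Frac}A_C$, and the restriction maps between these rings are flat. An \emph{$l$-module} is a family of $\BB_l(A)$-modules of finite length with semilinear $G_K$-action, given for $\rho$ close to $1$ and compatible with base change. The $l$-modules form an abelian category whose objects have finite length.

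A cocycle $a$ defines a simple object $\KK_C(a)$, killed by $\tau$, with a basis $e$ such that $g(e)=x^{a(g)}e$. It is isomorphic to its Tate twists, by means of $\sigma$. By Lemma~\ref{rk1}, $\KK_C(a)\simeq\KK_C(a')$ if and only if $a-a'$ is a coboundary. An $l$-module has \emph{type $a$} if all its simple constituents are isomorphic to $\KK_C(a)$.

\subsection{The Mellin transform}
Let $\LL$ be a de Rham $K$-local system on $U$ with no Kummer part. Let $\Pi=\pi_1(U)$ and $\Delta=\pi_1(U_{\Kb})$, and define $\kappa:\Pi\to\Zp$ by $g(t^{1/p^n})=\varepsilon_n^{\kappa(g)}t^{1/p^n}$. If $R$ is one of the rings $\Lambda[1/p]$, $A$ or $K[\sigma]/\sigma^m$, write $R(\kappa)$ for $Re$ with the semilinear action $g(e)=x^{\kappa(g)}e$. Put
\[ M=H^1\bigl(\Delta,\LL\otimes\Lambda[1/p](\kappa)\bigr). \]
This module has a semilinear action of $G_K$, which is linear on $H_K$.

Since $\Delta$ is free of some finite rank $r$, the module $M$ is the cokernel of a map $\LL\otimes\Lambda[1/p]\to(\LL\otimes\Lambda[1/p])^r$, and it commutes with base change. In particular its fibre at a root of unity $\zeta$ is $H^1(U_{\Kb},\LL\otimes\chi_\zeta)$, where $\chi_\zeta=\zeta^\kappa$. The map is injective modulo every maximal ideal. At roots of unity this holds because there is no Kummer part, and elsewhere because the monodromy of $\LL$ at $0$ is quasi-unipotent. Hence $M$ is free. It contains a free $G_K$-stable $\Lambda$-lattice, namely the bidual of the image of the integral cohomology.

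A \emph{stable subspace} is a $G_K$-stable $\KK$-subspace of $M_\KK=M\otimes_\Lambda\KK$.

\subsection{The de Rham comparison}\label{dR}
Let $Y^\circ\to U$ be a finite \'etale Galois cover, with group $G$, on which $\LL$ has unipotent local monodromy. Let $Y$ be its smooth compactification, with the log structure given by the boundary. We enlarge $K$ so that $Y$ is geometrically connected and its boundary points are rational.

We use the following results of Diao, Lan, Liu and Zhu \cite[\S\S2.4, 3.2, 3.4 and 3.6]{DLLZ}, which extend those of \cite{Sc,LZ}. Let $\mathbb V$ be a de Rham local system on $Y^\circ$ with unipotent local monodromy. With coefficients in $K$, one takes the direct factor corresponding to the inclusion $K\subset\bdr^+$.

\begin{enumerate}
\item There is a filtered bundle $\mathcal V$ on $Y$, with a logarithmic connection having nilpotent residues, such that $\mathbb V\otimes\OO\mathbb B_{\mathrm{dR},\log}\simeq\mathcal V\otimes_{\OO_Y}\OO\mathbb B_{\mathrm{dR},\log}$, compatibly with filtrations and connections. Its formation commutes with tensor products and pullbacks.
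\item The derived image on $Y$ of the sheaf $\mathbb V\otimes\mathbb B^+_{\mathrm{dR}}$ on the pro-Kummer \'etale site of $Y_C$ is $\Fil^0(\mathrm{DR}(\mathcal V)\hot\bdr)$. Here $\mathrm{DR}$ is the logarithmic de Rham complex. The same holds modulo $\tau^l$.
\item Through (2), the representation $H^i(Y^\circ_{\Kb},\mathbb V)$ is de Rham, with associated filtered space $H^i_{\mathrm{dR}}(Y^\circ,\mathcal V)$. The $\Fil^0$ of this space is $\mathbb H^i(Y,\Fil^0\mathrm{DR}(\mathcal V))$.
\end{enumerate}
Take $\operatorname{gr}^0$ in (1), filter the Higgs bundle $\operatorname{gr}\mathcal V$ by degree, and apply the Poincar\'e lemma. This gives the \emph{Hodge--Tate filtration} of $\mathbb V\otimes\hat\OO$, whose graded pieces are the $\operatorname{gr}^i\mathcal V\otimes_{\OO_Y}\hat\OO(-i)$.

Let $(E,\nabla,F^\bullet)$ be the bundle attached to $\LL$. After a Tate twist we assume that $F^0E=E$ and $F^{h+1}E=0$. Put $\omega=dt/t$ and $\theta=\nabla/\omega$. Then $\EE=H^0(Y^\circ,E)^G$ is a regular connection on $U$ with quasi-unipotent local monodromy. We speak of the monodromy of a connection through an embedding of $\Kb$ in $\mathbf C$. Its \emph{singular set} is the set of points of $\Gm$ where the local monodromy is nontrivial.

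\begin{lemm}\label{sing}
If $n$ is large enough, the singular set of every nonzero subconnection of $\EE|_{U_n}$ is nonempty and stable under multiplication by $p$-th roots of unity.
\end{lemm}

\begin{proof}
The Zariski closures of the monodromy groups on the $U_n$ decrease, so they are eventually constant. For large $n$, every subconnection on $U_n$ therefore comes from $U_{n-1}$. This gives the stability. A nonzero subconnection with empty singular set has a nonzero horizontal section on some $U[t^{1/m}]$. By (3) in degree $0$, applied on a suitable Galois cover, $\LL$ would then have a Kummer part.
\end{proof}

\section{Localization at a singular point}

In this section we fix $b\in\Gm\setminus U$ and a point $y\in Y$ above it, with ramification index $d$. After enlarging $K$, there is an analytic coordinate $z$ at $y$ such that $\log(t/b)=z^d/d$. Thus $\omega=z^d\,dz/z$.

\subsection{Sen theory on a small disc}
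Let $B$ run through the discs $|z|\leq|p|^i$, for $i$ large. Let $\tilde B$ be the universal pro-finite Kummer \'etale cover of $B$, with group $\Pi_B$ and geometric subgroup $\Delta_B$. It is log affinoid perfectoid \cite[\S5.3]{DLLZ0}. Put $\tilde R=\hat\OO(\tilde B)$. We choose compatible points $\tilde y\in\tilde B$ above $y$, and compatible maps $\Pi_B\to\Pi$. On the decomposition group of $\tilde y$, the map $\kappa$ factors through $G_K$ and is a Kummer cocycle $\kappa_b$ of $b$.

Let $\Phi_l(A)$ be the localization at $(\tau)$ of the $A\hot\bdr^+/\tau^l$-module
\[ \varinjlim_B H^1\bigl(\Delta_B,\ \LL\otimes(\mathbb B_{\mathrm{dR}}^+(\tilde B)/\tau^l)\hot A(\kappa)\bigr). \]
Restriction gives a $\KK$-linear equivariant map $M_\KK\to\Phi_l(A)$.

\begin{prop}\label{type}
The $\Phi_l(A)$ form an $l$-module $\Phi_l$ of type $\kappa_b$.
\end{prop}

\begin{proof}
The bundles $\operatorname{gr}^iE$ are free on $B$. The $\tau$-adic and Hodge--Tate filtrations therefore express $\LL\otimes\mathbb B_{\mathrm{dR}}^+(\tilde B)/\tau^l$ as a successive extension of Tate twists of $\tilde R$. These extensions split as extensions of Banach spaces. So they give long exact sequences in continuous cohomology after tensoring with $A(\kappa)$, and we have to compute $H^i(\Delta_B,\tilde R\hot A(\kappa))$.

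Let $\nu:\Delta_B\to\Zp$ be the Kummer character of $z$. The element $\log[(t/b)^\flat]-[z^\flat]^d/d$ of $\mathbb B_{\mathrm{dR}}^+(\tilde B)$ is divisible by $\tau$. The image $\beta\in\tilde R$ of the quotient satisfies
\[ g(\beta)-\beta=\kappa(g)-\nu(g)z^d\qquad(g\in\Delta_B). \]
The substitution $z=p^iz'$ identifies a smaller disc with $B$. It multiplies $\kappa$ and $z^d$ by $p^{id}$ and does not change $\nu$. So the equation has arbitrarily small solutions $\beta$ on small enough discs.

Given $A$, we may thus assume that $\sigma\beta$ and $\sigma z^d$ have norm $\leq|p|^2$, and that $x^{\kappa(g)}=\exp(\kappa(g)\sigma)$ in $A$ for $g\in\Delta_B$. The basis $e'=\exp(-\sigma\beta)e$ then satisfies
\[ g(e')=\exp(\nu(g)\sigma z^d)\,e'. \]
Let $R=\OO(B_C)$. By almost purity, the cohomology is that of $\hat{\mathbf Z}(1)$ acting on the completed direct sum of the $z^q(R\hot A)e'$, for $q\in\mathbf Q\cap[0,1)$. A generator $\gamma$ with $\nu(\gamma)=1$ acts on the summand of index $q$ by $\xi_q\exp(\sigma z^d)$, where $\xi_q$ is a root of unity. If $q\neq0$ then $|\xi_q-1|\geq|p|$, so $\gamma-1$ has an inverse bounded independently of $q$. Hence $H^i=0$ for $i\neq1$, and
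\[ H^1\simeq(R\hot A)/(\sigma z^d). \]

After inverting $\sigma$, the filtration of $H^1$ by the powers of $z$ has $d$ graded pieces, each equivariantly isomorphic to $H^1/z$. Let $I\simeq\hat{\mathbf Z}(1)$ be the geometric inertia group of $\tilde y$. Evaluation at $\tilde y$ gives a $G_K$-equivariant map
\[ H^1/z\longrightarrow H^1(I,A_C(\kappa_b))=A_C(\kappa_b)(-1). \]
It sends our generator to a unit, so it is an isomorphism. It commutes with shrinking $B$ and with changing $A$. The proposition follows by d\'evissage.
\end{proof}

Let $\zeta$ have order $p^n$, and suppose that $K$ contains $\zeta$ and $b^{1/p^n}$. For small $B$ we have $\kappa(\Pi_B)\subset p^n\Zp$. For $\rho$ close to $1$, the substitution $\iota:x\mapsto\zeta x$, with $\iota(e)=e$, then commutes with the action of $\Pi_B$ on $A(\kappa)$. So it acts on $\Phi_l$.

\begin{lemm}\label{transl}
Every subobject of $\Phi_l$ is stable under $\iota$.
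\end{lemm}

\begin{proof}
By restriction of scalars, view $\Phi_l$ as an $l$-module for the variable $x^{p^n}$. It is the direct sum of the eigenspaces of $\iota$. The filtration in the preceding proof is stable under $\iota$, and $\iota$ fixes $\sigma$ and the basis $e$ of each graded piece. The $\zeta^j$-eigenspace of a graded piece is thus spanned by $x^je$. Hence the $\zeta^j$-eigenspace of $\Phi_l$ has type $(\kappa_b+j(\cyc-1))/p^n$.

For $0\leq j<p^n$, these cocycles have distinct classes. The eigenspaces therefore have no common constituent, and a subobject is the sum of its intersections with them.
\end{proof}

\subsection{Microlocalization}
Let $\hat E$ be the completion of $E$ at $y$. We have $\theta(z^i\hat E)\subset z^{i-d}\hat E$. Let $s$ be a variable. The map $\sum v_js^j\mapsto\sum(-\theta)^jv_j$ induces an isomorphism
\[ \operatorname{coker}\bigl(\theta+s:\hat E[s]\to z^{-d}\hat E[s]\bigr)\simeq\hat E[1/z]. \]
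Indeed, the residue is nilpotent, so $\theta^j$ maps $z^{-d}\hat E/\hat E$ bijectively to $z^{-(j+1)d}\hat E/z^{-jd}\hat E$. The inverse isomorphism gives a map
\[ \mic_b:\hat E[1/z]\longrightarrow D_b=\operatorname{coker}\bigl(\theta+s:\hat E(\!(1/s)\!)\to z^{-d}\hat E(\!(1/s)\!)\bigr). \]

\begin{lemm}\label{mic}
{\rm (i)} Any lift to $z^{-d}\hat E$ of a basis of $z^{-d}\hat E/\hat E$ gives a $K(\!(1/s)\!)$-basis of $D_b$.

{\rm (ii)} The map $\mic_b$ is continuous for the $z$-adic and $1/s$-adic topologies. We have $\mic_b(\theta v)=-s\mic_b(v)$ and $\mic_b(tv)=T\mic_b(v)$, where $T$ is a bijection that is semilinear for $s\mapsto s+1$.

{\rm (iii)} If $v\in\EE$ and $\mic_b(v)=0$, then $b$ is not in the singular set of the subconnection generated by $v$.
\end{lemm}

\begin{proof}
The module $z^{-d}\hat E[\![1/s]\!]$ is the direct sum of $(1+s^{-1}\theta)\hat E[\![1/s]\!]$ and of the free module on the lifted basis, because this holds modulo $1/s$. This proves (i).

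In (ii), the map $T$ is $\xi(s)\mapsto t\,\xi(s+1)$. Continuity follows from the formula $\mic_b(v)=(-s)^{-i}\mic_b(\theta^iv)$.

For (iii), represent $v$ by $\sum v_js^j=(\theta+s)\xi$, with $\xi\in\hat E(\!(1/s)\!)$. For $i\geq0$, the coefficient of $s^{-i-1}$ in $\xi$ is $(-\theta)^iv$. All the $\theta^iv$ are therefore regular at $y$, hence at every point above $b$. Over the local ring of $\Gm$ at $b$, they generate a lattice stable under $\theta$.
\end{proof}

\subsection{Comparison of the two localizations}
We now put $s=\sigma/\tau$. The local system $(K[\sigma]/\sigma^m)(\kappa)$ is de Rham. Indeed $\exp(-s\log([t^\flat]/t))\,e$ is an invariant basis lying in $\Fil^0$, and $\nabla$ multiplies it by $s\omega$. The bundle attached to $\LL_m=\LL\otimes(K[\sigma]/\sigma^m)(\kappa)$ is therefore $E[s]/s^m$, with connection $\nabla+s\omega$ and with $s$ in filtration degree $-1$.

Let $\mathcal R=\Fil^0(E(B)\hot\bdr)$. By (2) of \S\ref{dR}, the group $H^1(B_C,\LL_m\otimes\mathbb B_{\mathrm{dR}}^+/\tau^l)$ is the cokernel, modulo $(\tau^l,\sigma^m)$, of
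\begin{equation}\label{cx}
\theta+s:\mathcal R[\![\sigma]\!]\longrightarrow\tau^{-1}z^{-d}\mathcal R[\![\sigma]\!].
\end{equation}
Let $\BB=\varprojlim_l(\bdr^+/\tau^l)(\!(\sigma)\!)$. This is a complete discrete valuation ring with uniformizer $\tau$, and it contains $K(\!(\sigma)\!)$ and $K[\![1/s]\!]$. Let $\Psi$ be the cokernel of the operator \eqref{cx} taken with coefficients in $\BB[\![z]\!]$.

Modulo $\tau$, the operator $\tau z^d(\theta+s)$ is the sum of $\sigma z^d$ and of the Higgs field, which is linear and nilpotent. It is therefore injective with finite-dimensional cokernel, and $\Psi$ is a finite free $\BB$-module. The argument of Lemma~\ref{mic}(i) applies over $\BB$ and gives
\[ \Psi[1/\tau]=D_b\otimes_{K(\!(1/s)\!)}\BB[1/\tau]. \]

Modulo $\tau^l$, the operator $\tau\theta$ is nilpotent on $\mathcal R[1/z]$. So the image of \eqref{cx} modulo $\tau^l$ contains all multiples of some power of $\sigma z$. The image of its cokernel in $\Psi/\tau^l$ is thus finitely generated over $(\bdr^+/\tau^l)[\![\sigma]\!]$, and we may pass to the limit over $m$. The maps $A\to K[\sigma]/\sigma^m$ then give a $\BB_l(A)$-linear map $\Phi_l(A)\to\Psi/\tau^l$. Passing to the limit over $l$, we obtain a $\KK$-linear map $M_\KK\to\Psi$.

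Let $N$ be a stable subspace. Let $N_l$ be the subobject of $\Phi_l$ generated by its image, and let $Z$ be the $\BB$-submodule of $\Psi$ generated by its image. Put
\[ W_b(N)=Z[1/\tau]\cap(D_b\otimes\Kb). \]
This is a vector space over the field $K(\!(1/s)\!)\otimes\Kb$. It does not change when we enlarge $K$. The image of $Z$ in $\Psi/\tau^l$ is generated by that of $N_l$, and $Z$ is closed. So $W_b(N)$ depends only on the $N_l$.

\begin{prop}\label{mult}
The dimension of $W_b(N)$ is at most the multiplicity $m_b$ of $\KK_C(\kappa_b)$ as a constituent of $N\otimes_\KK\KK_C$. If $W_b(N)\neq0$, there is a nonzero $\KK$-linear equivariant map $N\to\KK_C(\kappa_b)$.
\end{prop}

\begin{proof}
The $l$-module $N\otimes_\KK\BB_l$ is a successive extension of $l$ copies of $N\otimes_\KK\KK_C$. Its quotient $N_l$ has type $\kappa_b$ by Proposition~\ref{type}, so it has length at most $lm_b$. The image of $Z$ in $\Psi/\tau^l$ has length $l\operatorname{rk}Z+O(1)$. Hence $\dim W_b(N)\leq\operatorname{rk}Z\leq m_b$.

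If $W_b(N)\neq0$, then some $N_l$ is nonzero. A simple quotient of $N_l$ gives the required map.
\end{proof}

\begin{prop}\label{section}
If $N\neq0$, there is a nonzero $v\in\EE$ with the following properties.

{\rm (i)} As a section of $E$, it is regular above $0$ and $\infty$. At a point of ramification index $d$ above $\Gm\setminus U$, it has a pole of order at most $(h+2)d$.

{\rm (ii)} For every $b\in\Gm\setminus U$, we have $\mic_b(v)\in W_b(N)$.
\end{prop}

\begin{proof}
Let $\hat M=M\otimes_\Lambda K[\![\sigma]\!]$, and let $\hat N$ be its intersection with $N\otimes_\KK K(\!(\sigma)\!)$. Then $\hat N/\sigma^m$ is a subrepresentation of $\hat M/\sigma^m=H^1(Y^\circ_{\Kb},\LL_m)^G$, so it is de Rham. Since $F^0E=E$, we have $\Fil^0\mathrm D_{\mathrm{dR}}(\hat N/\sigma)\neq0$. The functor $\Fil^0\mathrm D_{\mathrm{dR}}$ is exact on de Rham representations. So there is a nonzero element
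\[ c\in\varprojlim_m\bigl((\hat N/\sigma^m)\otimes\bdr^+\bigr)^{G_K}. \]

For $m\geq h+2$, the complex $\Fil^0\mathrm{DR}(E[s]/s^m)$ does not depend on $m$. It is
\[ \mathcal C=\Bigl[\,\bigoplus_{j=0}^{h}F^jE\cdot s^j\ \xrightarrow{\ \nabla+s\omega\ }\ \bigoplus_{j=0}^{h+1}F^{j-1}E\otimes_{\OO_Y}\Omega^1_Y(\log)\cdot s^j\,\Bigr]. \]
By (3) of \S\ref{dR}, we may view $c$ as an element of $\mathbb H^1(Y,\mathcal C)^G$. On an affine open subset of $Y$ it is represented by a polynomial $\sum v_js^j\omega$. The rational section $v=\sum(-\theta)^jv_j$ is independent of the choices, so it lies in $\EE$. It satisfies (i), because $\omega$ generates $\Omega^1_Y(\log)$ above $0$ and $\infty$ and vanishes to order $d$ at the other boundary points.

If $v=0$, then on $Y^\circ$ the polynomial $\sum v_js^j$ is in the image of $\theta+s$. By (3) this gives $c=0$. Hence $v\neq0$.

Finally, $c$ lies in $\hat N\otimes_{K[\![\sigma]\!]}\bdr^+[\![\sigma]\!]$, so its image in $\Psi$ lies in $Z$. The comparison (3) is induced by (2), so it is compatible with restriction to $B$. The image of $c$ is therefore the class of $\sum v_js^j$, which is $\mic_b(v)$.
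\end{proof}

\section{Tate classes}

In this section we prove Theorem~\ref{B}, and then deduce Theorem~\ref{A}.

\subsection{Interpolation of $H$-finite vectors}\label{interp}
We need the following theorem of Monsky \cite[\S2]{Mo}. The pairs of $p$-power roots of unity at which a nonzero element of $\Zp[\![x_1-1,x_2-1]\!]$ vanishes lie in finitely many subgroups $\{x_1^{u_1}x_2^{u_2}=1\}$, with $(u_1,u_2)\in\Zp^2\setminus\{0\}$.

\begin{prop}\label{kummer}
Suppose that the fibres of $M$ at infinitely many roots of unity contain a nonzero $H$-finite vector. After enlarging $K$, there are a cocycle $a$ and a stable subspace $N_0\neq0$ such that $N_0\otimes_\KK K(\!(\sigma)\!)$ has a basis $(e_i)$ with $g(e_i)=x^{a(g)}e_i$ for all $g\in G_K$.
\end{prop}

\begin{proof}
The group $H_K$ acts on the $H$-finite vectors of each fibre through a finite group. By Jordan's theorem, there is an integer $J$, depending only on the rank of $M$, such that the commutators $[g_1^J,g_2^J]$, with $g_1,g_2\in H_K$, fix all these vectors. Let $M'\subset M$ be the submodule fixed by these commutators. It is the kernel of a single matrix, so its fibre at almost every root of unity contains the $H$-finite vectors.

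The Zariski closure of the image of $H_K$ in $\mathrm{GL}(M')$ satisfies $[g_1^J,g_2^J]=1$. Its identity component is therefore commutative. After enlarging $K$, the action of $H_K$ on $M'$ is commutative.

The eigencharacters of this action take values in the integral closure $\Lambda'$ of $\Lambda$ in a finite extension of its fraction field. One of them, say $\psi$, has finite order at infinitely many points of $\Lambda'$ lying above roots of unity. We may assume that $\psi$ is trivial modulo the maximal ideal.

Let $g\in H_K$. The map $\Zp[\![x_1-1,x_2-1]\!]\to\Lambda'$ sending $(x_1,x_2)$ to $(x,\psi(g))$ has a nonzero kernel. By Monsky's theorem, some element $x^{u_1}\psi(g)^{u_2}-1$ vanishes at infinitely many points. It is then zero, and $u_2\neq0$. Hence $\log\psi(g)=a(g)\log x$, for a continuous homomorphism $a:H_K\to\Qp$. If $a(g)\in\Zp$, then $\psi(g)x^{-a(g)}$ is one of the finitely many roots of unity in $\Lambda'$. After enlarging $K$, we thus have $\psi=x^a$ with $a:H_K\to\Zp$.

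The group $G_K$ permutes the finitely many eigencharacters of $H_K$ on $M$ that have this form. We may assume that it fixes $\psi$. This means that $a(gg_1g^{-1})=\cyc(g)a(g_1)$ for $g\in G_K$ and $g_1\in H_K$. We may also assume that $G_K/H_K\simeq\Zp$. This group has cohomological dimension $1$, so $a$ extends to a cocycle. Let $N_0$ be the $\psi$-eigenspace in $M_\KK$.

Define $\hat N_0$ as in the proof of Proposition~\ref{section}, and multiply the action of $g$ on it by $x^{-a(g)}$. The resulting action on $\hat N_0/\sigma^m$ factors through $G_K/H_K$. It is Hodge--Tate, being a quotient of the tensor product of the original action with $(K[\sigma]/\sigma^m)(-a)$, whose weights are distinct integers. So the Lie algebra of $G_K/H_K$ acts semisimply, with integer eigenvalues.

An eigenbasis modulo $\sigma$ therefore lifts to an eigenbasis of $\hat N_0$. The eigenspaces are finite-dimensional, so an open subgroup of $G_K$ acts on each basis vector by a power $\cyc^j$. Dividing that vector by $\sigma^j$ gives the basis $(e_i)$.
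\end{proof}

\subsection{Vanishing of $H$-finite vectors}

\begin{proof}[Proof of Theorem~\ref{B}]
We may replace $U$ by any $U_n$. We can therefore assume that the conclusion of Lemma~\ref{sing} holds on $U$ itself. Suppose that the theorem is false, and take $a$ and $N_0$ as in Proposition~\ref{kummer}. We fix $K$ from now on.

Let $N\subset N_0$ be a nonzero stable subspace of minimal dimension. Since $K(\!(\sigma)\!)^{G_K}=K$, the reduced echelon form of $N\otimes_\KK K(\!(\sigma)\!)$ in the basis $(e_i)$ has entries in $K$. So this space also has a basis on which $g$ acts by $x^{a(g)}$.

Let $v$ be given by Proposition~\ref{section}. The singular set of the subconnection generated by $v$ contains two points $b$ and $b'=\varepsilon_1b$. By Lemma~\ref{mic}(iii), the spaces $W_b(N)$ and $W_{b'}(N)$ are nonzero. Proposition~\ref{mult} gives nonzero equivariant maps
\[ \phi:N\to\KK_C(\kappa_b),\qquad\phi':N\to\KK_C(\kappa_{b'}). \]
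They are injective, by the minimality of $N$.

Let $\alpha\in C$ be attached to the cocycle $a-\kappa_b$. Applying Lemma~\ref{rk1}(i) to the images of the basis above, we get $\phi(N)\subset x^\alpha K(\!(\sigma)\!)e$. Lemma~\ref{rk1}(iii) then gives $\phi(N)\subset\KK e$. Thus $N$ has dimension $1$, and
\[ \KK_C(\kappa_b)\simeq N\otimes_\KK\KK_C\simeq\KK_C(\kappa_{b'}). \]
The Kummer cocycle of the primitive $p$-th root of unity $\varepsilon_1$ is then a coboundary. This is a contradiction.
\end{proof}

\subsection{Algebraic cycles}

\begin{proof}[Proof of Theorem~\ref{A}]
Embed $k$ in a finite extension $K$ of $\Qp$. Let $R^i$ be the restriction of $R^if_*\Qp$ to $U$. It is de Rham \cite{Sc} and geometrically semisimple \cite[II, 4.2]{De}. So $R^i=R^i_1\oplus R^i_2$, where $R^i_1$ is geometrically a sum of Kummer characters and $R^i_2$ has no Kummer part. The parabolic cohomology of $R^i_1$ on $U_n$ is zero.

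Choose $n_0$ such that, for all $i$, the space $H^0(U_{n,\bar k},R^i)$ is constant for $n\geq n_0$, and Theorem~\ref{B} applies to $R^i_2$ and every $\chi$ of order $>p^{n_0}$.

Let $\pi:X_n\to X_{n_0}$ be the projection, and let $\xi$ be a Tate class of degree $2j$ on $X_n$. Put $\xi'=\xi-p^{n_0-n}\pi^*\pi_*\xi$. The restriction of $\xi'$ to $X_n^\circ$ involves only characters of order $>p^{n_0}$. Consider the Leray sequence
\[ 0\to H^1(U_{n,\bar k},R^{2j-1})\to H^{2j}(X^\circ_{n,\bar k},\Qp)\to H^0(U_{n,\bar k},R^{2j})\to0. \]
The image of $\xi'$ on the right is zero, so its restriction lies in the left-hand term. It comes from $X_n$, so it is parabolic, by the decomposition theorem. Its component in $R_1^{2j-1}$ is therefore zero. Its component in $R_2^{2j-1}$ is $H$-finite, so it is zero by Theorem~\ref{B}. Hence $\xi'$ is vertical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Acor}]
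Keep the notation $\xi'$. A vertical class is a sum of Gysin images of classes on resolutions of the components of $X_n\setminus X_n^\circ$ \cite[III, 8.2.8]{De}.

In case (i), the covering group acts trivially on the fibres over $0$ and $\infty$. These fibres are therefore not needed to express $\xi'$. The other fibres are copies of the singular fibres of $f$. The category of motives for absolute Hodge classes is semisimple \cite[II, \S6]{DMOS}. So the Gysin map has a section on its image that commutes with an open subgroup of the Galois group. Thus $\xi'$ is the image of Tate classes of codimension $j-1$. This proves (i) for $n\geq n_0$, and the lower levels follow by pushforward.

In case (ii), the $p$-adic component of an absolute Hodge class is a Tate class \cite[I, 2.9]{DMOS}, so $\xi'$ is vertical. Polarizable Hodge structures are semisimple, so $\xi'$ is a Gysin image of Hodge classes of degree $2$. These are algebraic by the theorem of Lefschetz.
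\end{proof}

\section{Irreducibility}

To prove Theorem~\ref{C}, we first bound the endomorphisms of $V(\LL,\chi)$. We then show that stable subspaces are large.

\subsection{Morphisms}

\begin{prop}\label{hom}
Let $\LL_1$ and $\LL_2$ be de Rham $\overline{\mathbf Q}_p$-local systems, geometrically irreducible and with no Kummer part. Let $r$ be the number of $\lambda\in\Kb^\times$ such that the translate of $\LL_1$ by $\lambda$ is generically isomorphic to $\LL_2$ over $\Kb$. For almost all $\chi$, the space of $H$-finite vectors in $\operatorname{Hom}(V(\LL_1,\chi),V(\LL_2,\chi))$ has dimension at most $r$.
\end{prop}

\begin{proof}
We use two facts from \cite{GL,Ka,Kr}. First, perverse sheaves on $\mathbf G_{m,\Kb}$, modulo the lisse ones, form a Tannakian category under convolution. The dual $P^\vee$ is the pullback of the Verdier dual by $t\mapsto1/t$. Second, for a given $P$ and almost all $\chi$, the groups $H^i_c(P\otimes\chi)$ and $H^i(P\otimes\chi)$ agree. They vanish for $i\neq0$, and for all $i$ if $P$ is lisse.

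Let $P_i$ be the middle extension of $\LL_i[1]$ to $\Gm$, and let $Q={}^pH^0(P_1^\vee*_!P_2)$. For almost all $\chi$, duality and the K\"unneth formula give
\[ \operatorname{Hom}(V(\LL_1,\chi),V(\LL_2,\chi))=H^0(\mathbf G_{m,\Kb},Q\otimes\chi). \]
The stalk of $Q$ at a general $K$-point is a quotient of $H^1_c$ of a de Rham local system on a curve, so it is de Rham. A local system with one de Rham stalk is de Rham \cite{LZ}. Thus each simple constituent of $Q$ over $K$ is either punctual, or lisse, or the middle extension of a de Rham local system with no Kummer part. By Theorem~\ref{B}, only the punctual ones can contribute $H$-finite vectors, for almost all $\chi$.

In the Tannakian category, $Q$ is a tensor product of simple objects, so it is semisimple. The multiplicity in $Q$ of the punctual sheaf $\delta_\lambda$ is therefore $\dim\operatorname{Hom}(\delta_\lambda*P_1,P_2)$. These multiplicities add up to $r$.
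\end{proof}

\subsection{Dimension of stable subspaces}
For $b\in\Gm\setminus U$, let $r_b$ be the rank of $\gamma_b-1$, where $\gamma_b$ is the local monodromy of $\EE$ at $b$.

\begin{prop}\label{large}
If $\EE\otimes\Kb$ is an irreducible connection and $N$ is a nonzero stable subspace, then $\dim W_b(N)\geq r_b$ for every $b$.
\end{prop}

\begin{proof}
Put $W=W_b(N)$. Let $\zeta$ have order $p^n$, enlarge $K$ as in Lemma~\ref{transl}, and let $\LL'=\LL\otimes\chi_\zeta$. The substitution $\iota$ is a semilinear $\Pi$-equivariant bijection from $\LL\otimes A(\kappa)$ to $\LL'\otimes A(\kappa)$. It carries $N$ to a stable subspace $N'$ for $\LL'$.

For $\LL'$ we use the cover of $Y$ obtained by adjoining $t^{1/p^n}$. It is \'etale above $\Gm$, and small discs $B$ lift to it. On these discs $\LL'=\LL$, so $\Phi_l$, $\Psi$ and $D_b$ are the same for both local systems. By Lemma~\ref{transl}, $N'_l=\iota(N_l)=N_l$ for all $l$. Hence $W_b(N')=W$.

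The connection attached to $\LL'$ is $t^u\EE$, for some $u\in[0,1)$ with denominator $p^n$. Applying Proposition~\ref{section} to $N'$, we obtain a nonzero $v_u\in\EE\otimes\Kb$ such that
\begin{equation}\label{cond}
\mic_b\bigl((t/b)^uv_u\bigr)\in W.
\end{equation}
By (i) of that proposition, $tv_u$ is regular above $0$, $v_u$ is regular above $\infty$, and its other poles have bounded order. So all the $v_u$ lie in one finite-dimensional $\Kb$-vector space $S$.

Now regard $u$ as a variable. The coefficients of $(t/b)^u=\exp(uz^d/d)$ are polynomials in $u$, and $\mic_b$ is continuous. Expanding in powers of $1/s$ modulo $W$, we see that \eqref{cond} is a system of linear equations on $S$ with coefficients in $\Kb[u]$. It has a nonzero solution for infinitely many values of $u$. So it has a nonzero solution $v(u)\in S[u]$. In particular
\[ \mic_b(t^uv(u))\in W\qquad\text{for all }u\in\mathbf Z. \]

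Let $w\neq0$ be the leading coefficient of $v(u)$. For a fixed $u\in\mathbf Z$, the vectors $\mic_b(t^jv(u+j))$, for $j\in\mathbf Z$, all lie in $T^{-u}W$. The exterior product of any $\dim W+1$ of them is a polynomial in $u$ that vanishes on $\mathbf Z$, so it is zero. Taking its top coefficient, we find that the $\mic_b(t^jw)$ span a space of dimension at most $\dim W$. By Lemma~\ref{mic}(ii), this space contains $\mic_b(\EE')$, where $\EE'=\Kb[t^{\pm1},\theta]\,w$.

Since $\EE\otimes\Kb$ is irreducible, the $\mathcal D$-module $\EE'$ contains its minimal extension to $\Gm$. The filtration by the order at $y$, divided by $d$, is the Kashiwara--Malgrange filtration $V^\bullet$ at $b$. For the minimal extension, $V^{-1}/V^0$ is the space of vanishing cycles, which has dimension $r_b$ \cite{Ma}. So $\EE'$ contains $r_b$ elements of $z^{-d}\hat E\otimes\Kb$ that are linearly independent modulo $\hat E\otimes\Kb$. Their images under $\mic_b$ are independent, by Lemma~\ref{mic}(i). Hence $r_b\leq\dim W$.
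\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Kummer characters are invariant under translations, so $\LL$ has no Kummer part. By Proposition~\ref{hom}, for almost all $\chi$ the only $H$-finite endomorphisms of $V(\LL,\chi)$ are the scalars.

Enlarge $K$ so that the points of $\Gm\setminus U$ are rational. Let $m$ be the number of roots of unity of order prime to $p$ in $K$. Shrink $U$ so that it is stable under them, and replace $\LL$ by its direct image under $t\mapsto t^m$. This permutes the spaces $V(\LL,\chi)$. The new local system is geometric and has no Kummer part. It is geometrically irreducible by Mackey's criterion. Moreover the cocycles $\kappa_b$, for $b\in\Gm\setminus U$, now have distinct classes over every finite extension of $K$.

The connection $\EE$ is a subquotient of a Gauss--Manin connection \cite{Sc,DLLZ}, so it is semisimple. Its endomorphisms are scalars, by the comparison theorem in degree $0$. Thus $\EE\otimes\Kb$ is irreducible. By Propositions~\ref{mult} and~\ref{large}, every nonzero stable subspace $N$ satisfies
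\[ \dim N\ \geq\ \sum_bm_b\ \geq\ \sum_br_b. \]

Let $M^{\mathrm{par}}\subset M$ be the kernel of restriction to the inertia groups at the punctures. Its fibre at almost every $\zeta$ is $V(\LL,\chi_\zeta)$. The de Rham comparison is compatible with the map $H^1_c\to H^1$ \cite{LLZ}. So this fibre has the dimension of the parabolic cohomology of the corresponding connection $t^u\EE$. By the Euler characteristic formula, this dimension is $\sum_br_b$ for almost all $\zeta$.

It follows that the generic fibre $P$ of $M^{\mathrm{par}}$ has no proper nonzero $G_K$-stable subspace. The socle of $P$ for $H_K$ is $G_K$-stable, so $H_K$ acts semisimply on $P$. The commutant of $H_K$ consists of scalars, since this holds in almost all fibres. Hence $H_K$ spans $\operatorname{End}(P)$. It therefore spans $\operatorname{End}(V(\LL,\chi))$ for almost all $\chi$.

For such a $\chi$, an open normal subgroup of $H_K$ acts semisimply on $V(\LL,\chi)$, by Clifford's theorem. Its commutant consists of $H$-finite endomorphisms. After discarding finitely many more $\chi$, independently of the subgroup, these are scalars. The action is then irreducible.
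\end{proof}

\end{document}
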